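\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\newcommand{\alg}[1]{\textnormal{\texttt{#1}}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\hS}{\hat{S}}

\title{Streaming Submodular Maximization over $p$-Matchoids\\ via Local Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a nonnegative submodular function under a
$p$-matchoid constraint in one pass over a stream. The best known
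approximation factors have the form $4p+O(1)$. We obtain the factor
$p+2\sqrt p+O(1)$ in polynomial time, storing $O(k\log k)$ elements, where $k$
bounds the size of a feasible set. For non-monotone functions this improves the
known bound for every $p\ge1$. For monotone functions the factor is
$(\sqrt p+1)^2+\eps$. For modular functions it is $p+\eps$, which proves a
conjecture of Garg, Jordan and Svensson. We also show that for hypergraph
matchings accessed through a feasibility oracle, the optimal one-pass factor is
$p+\Theta(\sqrt p)$.
\end{abstract}

\section{Introduction}

A set function $f:2^{\N}\to\mathbb{R}$ is \emph{submodular} if
$f_A(e)\ge f_B(e)$ whenever $A\subseteq B\subseteq\N$ and $e\notin B$, where
$f_A(e)=f(A+e)-f(A)$ is the \emph{marginal value} of $e$. It is \emph{modular}
if equality always holds, and \emph{monotone} if no marginal value is negative.
We want to maximize a nonnegative submodular function over the independent sets
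$\I$ of a \emph{$p$-matchoid}, a family of matroid constraints in which each
element takes part in at most $p$. Intersections of $p$ matroids and
$b$-matchings in hypergraphs of rank $p$ are the standard examples.

We work in the streaming model of Chekuri, Gupta and Quanrud \cite{CGQ}. The
elements arrive once, in adversarial order. The algorithm has a value oracle for
$f$ and a membership oracle for each matroid, and it knows an upper bound $k$ on
the size of an independent set. It queries only elements that it has stored, and
we measure space by the number of such elements. An algorithm has
\emph{factor} $c$ if its output $S$ satisfies $c\cdot\E f(S)\ge\OPT$, where
$\OPT=\max_{T\in\I}f(T)$.

The main theorem of \cite{CGQ} gives the factor $4p+\lambda_p$, up to $\eps$,
where $\lambda_p$ is the factor of an offline algorithm. Feldman, Karbasi and
Kazemi \cite{FKK} lowered this to $4p+2-o(1)$. The leading term $4p$ has not been
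improved for general $p$, even for modular functions. By comparison, the offline
greedy algorithm has factor $p+1$ for monotone functions \cite{FNW}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|}
\hline
objective & previous & this paper\\
\hline
modular, $p\ge3$ & $\min\{p^2,\ 2p-1+2\sqrt{p(p-1)}\}$ \cite{CS,Bad} & $p$\\
monotone, $p\ge2$ & $4p$ \cite{CK,CGQ} & $(\sqrt p+1)^2$\\
nonnegative & $2p+1+2\sqrt{p(p+1)}$ (R) \cite{FKK} & $(\sqrt p+1)^2+6/5$ (R)\\
\quad $p=1$ & $5.206$ (R) \cite{FLNSZ} & $5.124$ (R)\\
\quad $p=2$ & $9.899$ (R) \cite{FKK} & $7.015$ (R)\\
\quad $p=3$ & $13.929$ (R) \cite{FKK} & $8.545$ (R)\\
\hline
\end{tabular}
\caption{One-pass, polynomial-time factors for $p$-matchoids, omitting $\eps$.
(R) marks bounds in expectation. The previous modular bounds are quoted for
intersections of $p$ matroids.}
\label{tab}
\end{table}

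\paragraph{Our results.}
Throughout, let
\[
  \rho=(\sqrt p+1)^2 .
\]
Our main result (Theorem~\ref{thm:main}) is a one-pass algorithm for nonnegative
submodular functions with factor
\[
  \rho+\frac{1+\sqrt p+\lambda_p}{\rho},
\]
up to $\eps$. With known offline algorithms this is less than $\rho+6/5$. For
fixed $\eps$ the algorithm stores $O(k\log k)$ elements, as in \cite{CGQ}. We
obtain the factor $\rho$ itself if $f$ is monotone (Theorem~\ref{thm:mono}), and
also for non-monotone $f$ if exhaustive search is allowed after the pass
(Theorem~\ref{thm:exh}). A deterministic polynomial-time variant has factor at
most $\rho+7/3$ (Theorem~\ref{thm:det}), against $8p+\lambda_p$ in \cite{CGQ}.
For modular functions we obtain $p+\eps$, as conjectured in \cite{GJS}. See
Table~\ref{tab}.

It is natural to ask whether the $\sqrt p$ term can be removed, so that one pass
matches offline greedy. We show that it cannot for matchings in rank-$p$
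hypergraphs, if the algorithm sees the constraint only through a feasibility
oracle. Our algorithms still work in that model, and no algorithm with sublinear
storage has a factor below $p+\sqrt{p/2}-5/4$ (Theorem~\ref{thm:lb}). This lower
bound does not extend to algorithms that have a separate oracle for each
matroid, and the optimal factor for such algorithms remains open.

\paragraph{A brief overview of techniques.}
The algorithms of \cite{CK,CGQ,FKK} keep one feasible set and pay for every
exchange they make. The local ratio method, brought to streams by Paz and
Schwartzman \cite{PS}, postpones the choice. It stacks each element whose weight
exceeds a price, and extracts a solution at the end by scanning the stack
backwards. Garg, Jordan and Svensson \cite{GJS} defined prices for matroids, and
we use their definition unchanged. They showed that the greedy backward scan
fails for matroids. For two matroids they replaced it with a theorem on matroid
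kernels, and they observed that this theorem fails for three.

Our contribution is a backward scan that works for any number of matroids. It
keeps an element only if, in each of its matroids, the element is not spanned by
the elements already kept \emph{together with the earlier elements of at least
its level}. The analysis uses a potential that measures how much a set of future
elements overlaps the current stack. One identity for this potential both bounds
the value of the scan from below and bounds the optimum from above.

To pass from weights to submodular functions we use the multiplicative threshold
of Levin and Wajc \cite{LW}. To bound the space we use additive thresholds, as in
\cite{BMKK,CGQ}. For non-monotone functions we keep several disjoint stacks and
post-process their union, an idea of Alaluf et al.\ \cite{AEFNS} for cardinality
constraints. The post-processing uses subsampling in the spirit of
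\cite{FKK,LW}. Our deterministic variant is modeled on the simultaneous greedy
algorithm of \cite{FHK2}.

\paragraph{Related work.}
Factors with leading term $p$ were known for special constraints. Levin and Wajc
\cite{LW} obtained $3+2\sqrt2$ for monotone and $4+2\sqrt3\approx7.464$ for
non-monotone functions over matchings. The paper \cite{GJS} treats the
intersection of two matroids. Huang and Sellier \cite{HS} treat hypergraph
$b$-matchings together with one arbitrary matroid. For that class they obtain the
modular and monotone factors that we prove in general. Chekuri and Quanrud
\cite{CQ} used a related primal-dual algorithm for independent sets in
inductively independent graphs.

Two specialized monotone bounds remain better than ours. For one matroid the
factor $3.147$ is known \cite{FLNSZ}, and it is nearly optimal \cite{HMM}. For
matchings in simple graphs the factor $4.525$ is known \cite{HMY}. For general
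$p$-matchoids and monotone $f$, the factor $p+1+\eps$ is attainable with
$O(p/\eps)$ passes \cite{HTW}. Offline, $p/2+o(p)$ is attainable \cite{ST}.

On the negative side, polynomial-time algorithms have factor $\Omega(p)$ even
offline, unless $\mathrm{NP}\subseteq\mathrm{BPP}$ \cite{LST}. A streaming factor
of $o(p/\log p)$ requires space superpolynomial in $p$ \cite{FNSZ}. For $p=2$ our
modular bound is optimal, since no one-pass semi-streaming algorithm beats the
factor $2$ for unweighted matching \cite{AJX}.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:lr} analyzes the
backward scan and treats modular and monotone functions. Sections~\ref{sec:rand}
and~\ref{sec:det} give the randomized and deterministic algorithms for
non-monotone functions. Section~\ref{sec:lb} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Matchoids.}
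Let $\M_\ell=(\N_\ell,\I_\ell)$, $\ell\in[q]$, be matroids with
$\N_\ell\subseteq\N$, such that every element lies in at most $p$ of the sets
$\N_\ell$. The associated $p$-matchoid has the independent sets
$\I=\{S\subseteq\N: S\cap\N_\ell\in\I_\ell\text{ for all }\ell\}$. We write
$r_\ell(X)$ for the rank of $X\cap\N_\ell$ in $\M_\ell$. A set $X$ \emph{spans}
$e\in\N_\ell$ in $\M_\ell$ if $r_\ell(X+e)=r_\ell(X)$. The notation $\ell\ni e$
means that $e\in\N_\ell$. Elements $e$ with $\{e\}\notin\I$ are discarded on
arrival, so we assume that there are none. We take $0<\eps\le1/2$.

\paragraph{Offline algorithms.}
\alg{Offline} denotes any algorithm with factor $\lambda_p$ for nonnegative
submodular functions over $p$-matchoids. Since $p$-matchoids are $p$-extendible,
polynomial time suffices for $\lambda_p=(p+1)^2/p$ \cite{FHK}. For a single
matroid it suffices for $\lambda_1=1/0.401$ \cite{BF}.

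\paragraph{Random sets.}
We use the following lemma of Buchbinder, Feldman, Naor and Schwartz.

\begin{lemma}[\cite{BFNS}]\label{lem:bfns}
Let $f$ be nonnegative and submodular, and let $Y\subseteq\N$. If a random set
$R$ contains each element with probability at most $\eta$, not necessarily
independently, then $\E f(Y\cup R)\ge(1-\eta)f(Y)$.
\end{lemma}

Choosing $R$ uniformly among pairwise disjoint sets $U_1,\dots,U_d$ gives
\begin{equation}\label{eq:disjoint}
  \sum_{i=1}^d f(U_i\cup Y)\ge(d-1)f(Y).
\end{equation}

\section{Streaming Local Ratio}\label{sec:lr}

All of our algorithms are built from \emph{runs}. A run has parameters
$\alpha,\beta\ge0$. It holds a list $U$ of accepted elements, initially empty,
and a \emph{level} $h_\ell(u)>0$ for each $u\in U$ and $\ell\ni u$. For
$\theta>0$ let
\[
  F_\ell(\theta)=\{u\in U\cap\N_\ell: h_\ell(u)\ge\theta\}.
\]
Distinct elements are \emph{presented} to the run one at a time. When $e$ is
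presented, we compute from the current state
\[
  \pi_\ell(e)=\max\bigl(\{0\}\cup\{\theta>0:F_\ell(\theta)\text{ spans }e
  \text{ in }\M_\ell\}\bigr)\qquad(\ell\ni e),
\]
and then the \emph{weight}, \emph{price}, \emph{gain} and \emph{surplus} of $e$:
\[
  w(e)=f_U(e),\qquad \pi(e)=\sum_{\ell\ni e}\pi_\ell(e),\qquad
  g(e)=w(e)-\pi(e),\qquad \sigma(e)=w(e)-(1+\beta)\pi(e).
\]
These numbers are never revised. They satisfy
$\sigma(e)\le g(e)\le w(e)\le f_\emptyset(e)$.

We call $e$ \emph{good} if $\sigma(e)>\alpha$. A run may accept only good
elements, but it is not obliged to accept them. Accepting $e$ appends it to $U$
and sets
\[
  h_\ell(e)=\pi_\ell(e)+g(e)\qquad(\ell\ni e).
\]
An element that is not accepted leaves the state unchanged. The routine
\alg{Unwind} extracts a solution from a run.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\alg{Unwind}\\
\hspace*{1em}$S\gets\emptyset$\\
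\hspace*{1em}for each $u\in U$, from last to first\\
\hspace*{2.5em}for each $\ell\ni u$, let
$H_\ell=\{v\in U\cap\N_\ell: v\text{ precedes }u,\ h_\ell(v)\ge h_\ell(u)\}$\\
\hspace*{2.5em}if there is no $\ell\ni u$ such that $S\cup H_\ell$ spans $u$ in
$\M_\ell$, then $S\gets S+u$\\
\hspace*{1em}return $S$
\end{minipage}}
\end{center}

Each $\pi_\ell(e)$ is found by a greedy scan of $U\cap\N_\ell$ in decreasing
order of level. Hence presenting an element takes $O(p|U|+p)$ membership queries,
and \alg{Unwind} takes $O(p|U|^2)$.

\paragraph{Outline of the analysis.}
We show that \alg{Unwind} recovers the total gain of $U$, and that the total
price of any independent set is at most $p$ times that gain. Both facts follow
from Lemma~\ref{lem:step}, and both hold however the run chooses among good
elements. We then convert them into a bound on $f(U\cup T)$ for $T\in\I$.

\paragraph{Some notation for the analysis.}
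\begin{itemize}
\item $e_1,\dots,e_n$ are the presented elements, in order. $F^t_\ell(\theta)$ is
the set $F_\ell(\theta)$ just after $e_t$ is processed, and
$F^0_\ell(\theta)=\emptyset$.
\item $U$ is the final list and $\tS$ is the output of \alg{Unwind}.
\item For a set $X$ of presented elements, $w(X)$, $\pi(X)$, $g(X)$ and
$\sigma(X)$ denote sums over $X$.
\item The \emph{overlap} of a set $X$ with the run at time $t$ is
\[
  L_t(X)=\sum_{\ell=1}^q\int_0^\infty
  \Bigl[r_\ell\bigl(F^t_\ell(\theta)\bigr)+r_\ell(X)
  -r_\ell\bigl(F^t_\ell(\theta)\cup X\bigr)\Bigr]\,d\theta .
\]
The integrands are step functions that vanish for large $\theta$. Note that
$L_0(X)=0$ and $L_t(\emptyset)=0$.
\end{itemize}

\subsection{The overlap across one step}

Fix $e=e_t$ and $X\subseteq\{e_{t+1},\dots,e_n\}$. For $\ell\ni e$, let
\[
  \pi^X_\ell=\sup\bigl(\{0\}\cup\{\theta>0:F^{t-1}_\ell(\theta)\cup X
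  \text{ spans }e\text{ in }\M_\ell\}\bigr),\qquad
  \delta_\ell=\pi^X_\ell-\pi_\ell(e)\in[0,\infty].
\]
Thus $\delta_\ell$ is the amount by which contracting $X$ would raise the price
of $e$ in $\M_\ell$. The sets $F^{t-1}_\ell(\theta)$ shrink as $\theta$ grows and
are left-continuous in $\theta$. So, for $\theta>0$,
\begin{equation}\label{eq:span}
\begin{aligned}
  F^{t-1}_\ell(\theta)\text{ spans }e&\iff\theta\le\pi_\ell(e),\\
  F^{t-1}_\ell(\theta)\cup X\text{ spans }e&\iff\theta\le\pi_\ell(e)+\delta_\ell .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:step}
Let $\gamma=g(e)$ if $e$ is accepted, and $\gamma=0$ otherwise. Then
\begin{equation}\label{eq:skip}
  L_{t-1}(X)=L_t(X)-\sum_{\ell\ni e}\min\{\delta_\ell,\gamma\}.
\end{equation}
If $X+e\in\I$, then also
\begin{equation}\label{eq:take}
  L_{t-1}(X+e)=L_t(X)+\pi(e)+\sum_{\ell\ni e}\max\{\delta_\ell-\gamma,0\}.
\end{equation}
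\end{lemma}

\begin{proof}
Only the matroids containing $e$ contribute to the differences. Fix $\ell\ni e$
and write $F=F^{t-1}_\ell(\theta)$.

If $e$ is not accepted, then $L_t=L_{t-1}$ and \eqref{eq:skip} is trivial.
Otherwise $e$ joins $F$ exactly when $\theta\le\pi_\ell(e)+\gamma$. For these
$\theta$ the integrand grows by
\[
  \bigl[r_\ell(F+e)-r_\ell(F)\bigr]
  -\bigl[r_\ell(F\cup X+e)-r_\ell(F\cup X)\bigr].
\]
By \eqref{eq:span}, this equals $1$ if
$\pi_\ell(e)<\theta\le\pi_\ell(e)+\delta_\ell$, and $0$ otherwise. Integrating
over $\theta\le\pi_\ell(e)+\gamma$ gives $\min\{\delta_\ell,\gamma\}$. This
proves \eqref{eq:skip}.

Now let $X+e\in\I$. Then $X$ does not span $e$, so $\delta_\ell$ is finite.
Replacing $X$ by $X+e$ in $L_{t-1}$ increases the integrand by
\[
  1-\bigl[r_\ell(F\cup X+e)-r_\ell(F\cup X)\bigr],
\]
which is the indicator of $\theta\le\pi_\ell(e)+\delta_\ell$. Hence
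$L_{t-1}(X+e)=L_{t-1}(X)+\pi(e)+\sum_{\ell\ni e}\delta_\ell$. Substituting
\eqref{eq:skip} gives \eqref{eq:take}.
\end{proof}

\subsection{Relating $g(U)$ to $f(\tS)$}

\begin{lemma}\label{lem:unwind}
$\tS\in\I$ and $f(\tS)\ge f(\emptyset)+g(U)$.
\end{lemma}

\begin{proof}
\alg{Unwind} adds $u$ only when $S$ spans $u$ in none of its matroids, so
$\tS\in\I$. Let $S_t=\tS\cap\{e_{t+1},\dots,e_n\}$, and apply
Lemma~\ref{lem:step} to $e=e_t$ and $X=S_t$.

If $e\in U$, then $S_t$ is the set held by \alg{Unwind} when it examines $e$, and
$H_\ell=F^{t-1}_\ell(\pi_\ell(e)+g(e))$. By \eqref{eq:span}, \alg{Unwind} keeps
$e$ if and only if $\delta_\ell<g(e)$ for every $\ell\ni e$. There are three
cases.
\begin{itemize}
\item If $e\in\tS$, the sum in \eqref{eq:take} vanishes, so
$L_{t-1}(S_{t-1})=L_t(S_t)+\pi(e)$.
\item If $e\in U\setminus\tS$, some $\delta_\ell$ is at least $g(e)$, so
\eqref{eq:skip} gives $L_{t-1}(S_{t-1})\le L_t(S_t)-g(e)$.
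\item If $e\notin U$, then $L_{t-1}(S_{t-1})=L_t(S_t)$.
\end{itemize}
Summing over $t$, we get
\[
  0=L_0(\tS)-L_n(\emptyset)\le\pi(\tS)-g(U\setminus\tS).
\]
Therefore $w(\tS)=\pi(\tS)+g(\tS)\ge g(U)$.

Finally, build $\tS$ in order of presentation. The elements of $\tS$ that precede
$u$ were all in the list when $u$ was presented. By submodularity $u$ contributes
at least $w(u)$, so $f(\tS)\ge f(\emptyset)+w(\tS)$.
\end{proof}

\subsection{Upper bounding $f(U\cup T)$}

\begin{lemma}\label{lem:price}
If $T\in\I$ consists of presented elements, then
$\pi(T)\le p\cdot g(U\setminus T)$.
\end{lemma}

\begin{proof}
Let $T_t=T\cap\{e_{t+1},\dots,e_n\}$, and apply Lemma~\ref{lem:step} to $e=e_t$
and $X=T_t$. If $e\in T$, then \eqref{eq:take} gives
$L_{t-1}(T_{t-1})\ge L_t(T_t)+\pi(e)$. If $e\notin T$, the sum in \eqref{eq:skip}
has at most $p$ nonzero terms, so $L_{t-1}(T_{t-1})\ge L_t(T_t)-p\gamma$. Summing
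over $t$ gives $0\ge\pi(T)-p\cdot g(U\setminus T)$.
\end{proof}

\begin{lemma}\label{lem:union}
Let $\beta=1/\sqrt p$. Let $Y$ and $T$ be sets of presented elements, with
$T\in\I$. Then
\begin{enumerate}
\item[(a)] $f(U\cup Y)\le f(\emptyset)+w(U\cup Y)$;
\item[(b)] $w(u)\le(1+\sqrt p)\,g(u)$ for every $u\in U$;
\item[(c)] $w(U\cup T)\le\rho\cdot g(U\setminus T)+\sigma(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), build $U\cup Y$ in order of presentation. The elements that precede $e$
include the whole list at the time $e$ was presented, so $e$ contributes at most
$w(e)$.

For (b), an accepted element is good, so $\pi(u)\le w(u)/(1+\beta)$. Hence
$g(u)\ge\beta w(u)/(1+\beta)$.

For (c), part (b) and Lemma~\ref{lem:price} give
\[
  w(U\cup T)=w(U\setminus T)+(1+\beta)\pi(T)+\sigma(T)
  \le\bigl(1+\sqrt p+(1+\beta)p\bigr)\,g(U\setminus T)+\sigma(T),
\]
and the coefficient equals $\rho$.
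\end{proof}

\begin{corollary}\label{cor:greedy}
Let $T\in\I$ consist of presented elements, and suppose that the run accepted
every good element of $T$.
\begin{enumerate}
\item[(a)] If $\beta=1/\sqrt p$, then $f(U\cup T)\le\rho f(\tS)+k\alpha$.
\item[(b)] If $\beta=0$ and $f$ is modular, then $f(T)\le pf(\tS)+k\alpha$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\sigma(t)\le g(t)$ for $t\in T\cap U$, and $\sigma(t)\le\alpha$ for
$t\in T\setminus U$. So $\sigma(T)\le g(U\cap T)+k\alpha$. In case (a),
Lemma~\ref{lem:union} gives $f(U\cup T)\le f(\emptyset)+\rho\,g(U)+k\alpha$. In
case (b), Lemma~\ref{lem:price} gives
\[
  f(T)=f(\emptyset)+\pi(T)+\sigma(T)\le f(\emptyset)+p\,g(U)+k\alpha.
\]
Both claims now follow from Lemma~\ref{lem:unwind} and $f(\emptyset)\ge0$.
\end{proof}

\begin{remark}
For modular $f$, a run with $\alpha=\beta=0$ that accepts every good element is
the local ratio algorithm of \cite{GJS}, applied to $p$ matroids.
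Corollary~\ref{cor:greedy}(b) shows that its stack contains a $p$-approximate
solution, which is the property conjectured there.
\end{remark}

\subsection{Guessing $\alpha$}

We want $\alpha$ to be about $\eps\,\OPT/k$, so that $k\alpha$ is negligible and
$U$ is short. The next lemma adapts the guessing scheme of \cite{BMKK} to all of
our algorithms at once.

\begin{lemma}\label{lem:guess}
Let $\mathcal A(\alpha)$ be an algorithm that, during the stream, only maintains
$d$ runs with parameter $\alpha$ and does so deterministically. Let $c\ge p$.
Suppose that its output $S$ satisfies $c\cdot\E f(S)\ge(1-\eps)\OPT$ whenever
$0<\alpha\le\eps\,\OPT/(2k)$. Then the same guarantee can be achieved in one
pass, without being given $\alpha$, while storing
$O\bigl(1+\frac{dk}{p\eps}\log\frac k\eps\bigr)$ elements.
\end{lemma}

\begin{proof}
Let $\Delta=\OPT-f(\emptyset)$, and let $m_t$ be the largest of $0$ and the
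values $f_\emptyset(e)$ among the first $t$ arrivals. Its final value $m$
satisfies $m\le\Delta\le km$. If $m=0$, the empty set is optimal, and we always
include it among the candidate outputs. If $p\ge k$, we simply keep the best set
of size at most one. Its value is $f(\emptyset)+m\ge\OPT/p$. So assume that $m>0$
and $p<k$.

When the $t$th element arrives, we first update $m_t$. We then keep a copy of
$\mathcal A(\alpha)$ for each power of two $\alpha$ with
$\eps m_t/(4k)<\alpha<m_t$, and pass the element to these copies. There are
$O(\log(k/\eps))$ of them. A copy created at time $t$ has $\alpha\ge m_{t-1}$, so
no earlier element would have been good for it. It therefore behaves as if it had
seen the whole stream.

If a run in some copy reaches $K=\lceil4k/(\eps p)\rceil$ elements, we freeze
that copy and take \alg{Unwind} of that run as its output. Each copy thus stores
at most $dK\le5dk/(\eps p)$ elements. At the end we return the best output.

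Consider the power of two $\alpha$ with
$\eps\Delta/(4k)<\alpha\le\eps\Delta/(2k)$. Since $m\le\Delta\le km$, its copy is
created and never deleted. If that copy is not frozen, the hypothesis applies to
it. If it is frozen, Lemma~\ref{lem:unwind} shows that its output has value at
least $f(\emptyset)+K\alpha\ge f(\emptyset)+\Delta/p\ge\OPT/p$.
\end{proof}

\subsection{Bounds for the modular and monotone cases}

\begin{theorem}\label{thm:mono}
There are deterministic polynomial-time one-pass algorithms that store
$O(\frac k\eps\log\frac k\eps)$ elements and return $S\in\I$ with
\begin{align*}
  (1-\eps)\OPT&\le p\cdot f(S)&&\text{if $f$ is nonnegative and modular,}\\
  (1-\eps)\OPT&\le(\sqrt p+1)^2\cdot f(S)&&\text{if $f$ is nonnegative, monotone and submodular.}
\end{align*}
\end{theorem}

\begin{proof}
Use one run that accepts every good element, with $\beta=0$ or $\beta=1/\sqrt p$
respectively, and return $\tS$. Apply Corollary~\ref{cor:greedy} to an optimal
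set $T$, noting that $f(T)\le f(U\cup T)$ in the monotone case. Then apply
Lemma~\ref{lem:guess} with $d=1$.
\end{proof}

\section{Randomized Local Ratio}\label{sec:rand}

For non-monotone $f$, a bound on $f(U\cup T)$ need not say anything about $f(T)$.
We therefore keep $d$ runs with disjoint lists, so that \eqref{eq:disjoint}
applies. The cost is that a run misses the good elements taken by the others.
Those elements are still in memory at the end of the stream, and we offer them to
the run then. From now on $\beta=1/\sqrt p$.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\alg{Parallel-Runs}$(\alpha,d)$\\
\hspace*{1em}create $d$ empty runs\\
\hspace*{1em}for each element $e$ of the stream\\
\hspace*{2.5em}compute the surplus $\sigma_i(e)$ in every run $i$, and let $j$
maximize $\sigma_j(e)$\\
\hspace*{2.5em}if $\sigma_j(e)>\alpha$, then run $j$ accepts $e$\\
\hspace*{1em}let $U_1,\dots,U_d$ be the resulting lists, and let
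$V=U_1\cup\dots\cup U_d$

\medskip
\alg{Randomized-Local-Ratio}$(\alpha,d)$\\
\hspace*{1em}\alg{Parallel-Runs}$(\alpha,d)$\\
\hspace*{1em}for $i=1,\dots,d$\\
\hspace*{2.5em}for each $e\in V\setminus U_i$, in stream order\\
\hspace*{4em}present $e$ to run $i$; if it is good, accept it with probability
$1/\rho$\\
\hspace*{2.5em}$S_i\gets$ \alg{Unwind} of run $i$\\
\hspace*{1em}$S_0\gets\alg{Offline}(V)$\\
\hspace*{1em}return the best set $\hS$ among $S_0,\dots,S_d$
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:main}
Let $f$ be nonnegative and submodular, and let $\I$ be a $p$-matchoid whose
independent sets have size at most $k$. There is a one-pass algorithm that stores
$O(\frac{k}{\eps^2}\log\frac k\eps)$ elements and returns $\hS\in\I$ with
\[
  (1-\eps)\OPT\le\Bigl(\rho+\frac{1+\sqrt p+\lambda_p}{\rho}\Bigr)\E f(\hS),
  \qquad\rho=(\sqrt p+1)^2 .
\]
It runs in polynomial time if \alg{Offline} does.
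\end{theorem}

With $\lambda_p=(p+1)^2/p$, the fraction equals $1+(2+1/p-\sqrt p)/\rho$. This is
less than $6/5$ for $p\ge2$, and less than $1$ for $p\ge5$. For $p=1$ and
$\lambda_1=1/0.401$, the fraction is less than $1.124$. These are the bounds in
Table~\ref{tab}.

\paragraph{Outline of the analysis.}
Fix $T\in\I$, and let $Q=T\cap V$ be its stored part. Sampling at rate $1/\rho$
is enough for the gains of the sampled elements of $Q$ to pay for the surplus of
all of them. The sample can destroy value, but we charge this loss only against
$f(U_i\cup Q)$. The set $U_i\cup Q$ is in memory, so \alg{Unwind} and
\alg{Offline} together control its value.

\paragraph{Some notation for the analysis.}
The sets $U_i$, $V$ and $Q$ are deterministic. Testing an element does not change
a run, so we may regard run $i$ as being presented first with
$\N\setminus(V\setminus U_i)$, in stream order, and then with $V\setminus U_i$.
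Every element is then presented exactly once, and no element outside $V$ is good.

\subsection{Upper bounding $f(U_i\cup T)$}

\begin{lemma}\label{lem:run}
For each $i\in[d]$,
\[
  f(U_i\cup T)\le\rho\,\E f(S_i)+k\alpha+\frac1\rho f(U_i\cup Q).
\]
\end{lemma}

\begin{proof}
Let $U'\supseteq U_i$ be the final list of run $i$, and let $w,g,\sigma$ refer to
this run. An element of $T\setminus Q$ is presented at a time when the list is
contained in $U_i$. By submodularity,
\[
  f(U_i\cup T)\le f(U_i\cup Q)+w(T\setminus Q).
\]
Each element lies in $U'\setminus U_i$ with probability at most $1/\rho$.
Lemmas~\ref{lem:bfns} and~\ref{lem:union}(a) give
\[
  \Bigl(1-\frac1\rho\Bigr)f(U_i\cup Q)\le\E f(U'\cup Q)
  \le f(\emptyset)+\E\,w(U'\cup Q).
\]
The sets $U'\cup Q\subseteq V$ and $T\setminus Q$ partition $U'\cup T$. Adding
the two inequalities and applying Lemma~\ref{lem:union}(c), we get
\begin{equation}\label{eq:mid}
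  f(U_i\cup T)-\frac1\rho f(U_i\cup Q)
  \le f(\emptyset)+\E\bigl[\rho\,g(U'\setminus T)+\sigma(T)\bigr].
\end{equation}

We claim that
$\E\,\sigma(t)\le\alpha+\rho\,\E\bigl[g(t)\mathbf 1_{t\in U'}\bigr]$ for each
$t\in T$. Condition on everything that happens before $t$ is presented. If $t$ is
not good, then $\sigma(t)\le\alpha$. If $t$ is good, then it lies in $V$ and is
accepted with probability at least $1/\rho$. Since $0<\sigma(t)\le g(t)$ in that
case, the claim follows.

Summing over $T$ gives $\E\,\sigma(T)\le k\alpha+\rho\,\E\,g(U'\cap T)$. So the
right side of \eqref{eq:mid} is at most $f(\emptyset)+\rho\,\E\,g(U')+k\alpha$.
By Lemma~\ref{lem:unwind}, this is at most $\rho\,\E f(S_i)+k\alpha$.
\end{proof}

\subsection{Overall analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $f$ is nonnegative and submodular, $f(U_i\cup Q)\le f(U_i)+f(Q)$. By
Lemmas~\ref{lem:union} and~\ref{lem:unwind},
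\[
  f(U_i)\le f(\emptyset)+(1+\sqrt p)\,g(U_i)\le(1+\sqrt p)f(S_i).
\]
As $Q$ is an independent subset of $V$, we have $f(Q)\le\lambda_p\E f(S_0)$.
Substitute these bounds into Lemma~\ref{lem:run} and average over $i$. By
\eqref{eq:disjoint},
\[
  \Bigl(1-\frac1d\Bigr)f(T)\le
  \Bigl(\rho+\frac{1+\sqrt p+\lambda_p}{\rho}\Bigr)\E f(\hS)+k\alpha .
\]
Take $T$ optimal and $d=\lceil2/\eps\rceil$, and apply Lemma~\ref{lem:guess}.
\end{proof}

\subsection{A better bound with exhaustive search}

If time is not restricted after the pass, we match the monotone factor.

\begin{theorem}\label{thm:exh}
For nonnegative submodular $f$, there is a deterministic one-pass algorithm that
stores $O(\frac{k}{\eps^2}\log\frac k\eps)$ elements and returns $\hS\in\I$ with
$(1-\eps)\OPT\le\rho f(\hS)$. Its only superpolynomial step is a search over
subsets of the stored elements.
\end{theorem}

\begin{proof}
Call \alg{Parallel-Runs} with $d=\lceil2/\eps\rceil$, and return the best
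independent subset $\hS$ of $V$. Let $T$ be optimal. For the analysis only,
continue run $i$ by presenting just the elements of $(T\cap V)\setminus U_i$ and
accepting every good one. The resulting list $U'$ satisfies $U'\subseteq V$ and
$U'\cup T=U_i\cup T$. All of $T$ has been presented, and every good element of
$T$ has been accepted. Since \alg{Unwind} returns an independent subset of $V$,
Corollary~\ref{cor:greedy}(a) gives $f(U_i\cup T)\le\rho f(\hS)+k\alpha$. Average
over $i$ using \eqref{eq:disjoint}, and apply Lemma~\ref{lem:guess}.
\end{proof}

\section{A Deterministic Algorithm via Parallel Runs}\label{sec:det}

With about $\rho$ runs, neither sampling nor an offline algorithm is needed.
Each element goes to the run where its surplus is largest, so its gain there pays
for its surplus in all the runs.

\begin{theorem}\label{thm:det}
Let $f$ be nonnegative and submodular, and let $d=\lceil\rho\rceil$. There is a
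deterministic polynomial-time one-pass algorithm that stores
$O(\frac k\eps\log\frac k\eps)$ elements and returns $\hS\in\I$ with
\[
  (1-\eps)\OPT\le\frac{d^2}{d-1}f(\hS)\le\Bigl(\rho+\frac73\Bigr)f(\hS).
\]
\end{theorem}

\begin{proof}
Call \alg{Parallel-Runs}$(\alpha,d)$, unwind run $i$ to obtain $S_i$, and return
the best of these sets. This time we regard every element as presented to every
run in stream order. Let $g_i$ denote the gain in run $i$, and let $T$ be optimal.
Lemma~\ref{lem:union} and $\rho\le d$ give
\[
  f(U_i\cup T)\le f(\emptyset)+d\cdot g_i(U_i\setminus T)+\sigma_i(T).
\]
For $t\in T\setminus V$ we have $\sum_i\sigma_i(t)\le d\alpha$. For
$t\in T\cap U_j$ we have $\sum_i\sigma_i(t)\le d\,\sigma_j(t)\le d\,g_j(t)$.
Summing over $i$, and using \eqref{eq:disjoint} and Lemma~\ref{lem:unwind}, we get
\[
  (d-1)f(T)\le d f(\emptyset)+d\sum_{i=1}^d g_i(U_i)+dk\alpha
  \le d^2f(\hS)+dk\alpha .
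\]
Since $d\ge4$, we have $d/(d-1)\le2$ and
$d^2/(d-1)=d+1+1/(d-1)\le\rho+7/3$. Since $d\le4p$, Lemma~\ref{lem:guess} gives
the stated space bound.
\end{proof}

\section{A Lower Bound via Hidden Matchings}\label{sec:lb}

In this section the elements are the edges of a hypergraph of rank at most $p$,
with parallel edges allowed, and $\I$ is the family of matchings. This is a
$p$-matchoid. We use the common independence oracle of Feldman, Norouzi-Fard,
Svensson and Zenklusen \cite{FNSZ}, and call the resulting model the
\emph{feasibility-oracle model}. The algorithm does not see the vertices of an
edge. For any set of stored elements, including the arriving one, it may ask for
the value of the set and whether the set is a matching. It must output stored
elements. Its running time and its other memory are unrestricted.

\subsection{The algorithms with a feasibility oracle}

\begin{proposition}\label{prop:feas}
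Theorems~\ref{thm:mono}, \ref{thm:main}, \ref{thm:exh} and~\ref{thm:det} hold for
rank-$p$ hypergraph matchings in the feasibility-oracle model.
\end{proposition}

\begin{proof}
Describe $\I$ by one uniform matroid of rank one on $\{e,e'\}$ for each pair of
intersecting edges. With this description, $\pi(e)$ is the sum of $g(u)$ over the
previously accepted edges $u$ that meet $e$. \alg{Unwind} keeps an edge exactly
when it meets no edge already kept. Both operations need only feasibility queries
on stored pairs. The same oracle suffices for the offline algorithms of
Section~\ref{sec:prelim}.

An edge may now lie in more than $p$ matroids. The proofs of the approximation
guarantees used that bound only in Lemma~\ref{lem:price}, to limit the number of
nonzero terms in \eqref{eq:skip} when $e\notin T$. But $\delta_\ell=0$ unless
$\N_\ell$ contains an element of $X=T_t$, and $e$ meets at most $p$ edges of the
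matching $T_t$. So Lemma~\ref{lem:price} still holds.
\end{proof}

\subsection{The hard instance}

For the cardinality objective, the lower bound $p$ in this oracle model is due to
\cite{FNSZ}. We follow their scheme of hiding one useful element in each phase of
the stream, which also appears in \cite{HKMY}. The new ingredient is an objective
that penalizes the closely spaced matchings of decoys.

\begin{theorem}\label{thm:lb}
Let $p\ge3$, and let $s$ be the largest integer with $s(2s+1)\le p$, so that
$s>\sqrt{p/2}-5/4$. Let $k>p+s$, and let $n$ be a multiple of $k$. Consider a
randomized one-pass algorithm in the feasibility-oracle model that stores at most
$n/k^3$ elements. There is an instance with $n$ edges, matchings of size at most
$k$, and a monotone submodular objective, on which its output $S$ satisfies
\[
  \E f(S)\le\frac{k}{p+s}+2,\qquad\text{while}\qquad\OPT\ge k-p-s .
\]
In particular, no algorithm that stores $o(n)$ elements for each fixed $k$ has a
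factor below $p+s$.
\end{theorem}

The stream has $k$ phases of $m=n/k$ elements each, with fixed identifiers in a
fixed order. In each phase $j$, one element $o_j$ is chosen uniformly and
independently to be \emph{special}. The others are \emph{decoys}.

The vertices are $v_1,\dots,v_{k+p-1}$. The special element $o_j$ is the edge
$\{v_j\}$, and every decoy of phase $j$ is the edge $\{v_j,\dots,v_{j+p-1}\}$.
Thus two elements of the same phase always intersect. Elements of phases $i<j$
intersect if and only if the earlier one is a decoy and $j-i<p$.

To define $f$, give each element $e$ an independent fair coin $\xi_e\in\{0,1\}$.
For $i\in[k]$ and $0\le a<s$, create a \emph{feature} $(i,a)$ of weight
\[
  \mu_a=\frac{2(s-a)}{s(s+1)},\qquad\text{so that}\quad\sum_{a=0}^{s-1}\mu_a=1 .
\]
The feature $(i,a)$ is covered by
\begin{itemize}
\item each element $e$ of phase $i$ with $\xi_e=1$, and
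\item all elements of phase $i+p+a$, if that phase exists and $\xi_{o_i}=0$.
\end{itemize}
Let $f(X)$ be the expected total weight of the features covered by $X$, where the
expectation is over the coins. This is a weighted coverage function, so it is
monotone and submodular. Also $f\le k$.

\begin{lemma}\label{lem:gap}
$\OPT\ge k-p-s$, and every matching $X$ of decoys has $f(X)\le1+k/(p+s)$.
\end{lemma}

\begin{proof}
The special elements form a matching. If $i\le k-p-s$, the feature $(i,a)$ is
covered by $o_i$ or by $o_{i+p+a}$ for every outcome of the coins. This gives the
first claim.

An element of phase $j$ can cover only the features $(j,a)$ and $(j-p-a,a)$.
These have total weight at most $2$, and it covers each with probability $1/2$.
So every singleton has value at most $1$.

Build $X$ in stream order. Let $e$ and $e'$ be consecutive in $X$, in phases $i$
and $i+b$. Then $b\ge p$. We claim that $e'$ contributes at most $b/(p+s)$. This
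is clear if $b\ge p+s$. Otherwise $b=p+a$ with $0\le a<s$. Both elements cover
$(i,a)$ when $\xi_e=1$ and $\xi_{o_i}=0$, which has probability $1/4$ because
$e\ne o_i$. By submodularity, $e'$ contributes at most
\[
  f_{\{e\}}(e')\le1-\frac{\mu_a}{4}=1-\frac{s-a}{2s(s+1)}
  \le1-\frac{s-a}{p+s}=\frac{b}{p+s},
\]
where we used $2s(s+1)\le p+s$. The first element of $X$ contributes at most $1$,
and the gaps $b$ sum to less than $k$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Fix the random bits of the algorithm. On subsets of the first $j$ phases, both
feasibility and the value of $f$ are determined by $o_1,\dots,o_{j-1}$. Hence the
set stored at the end of phase $j$ is independent of $o_j$. It contains $o_j$
with probability at most $(n/k^3)/m=1/k^2$. So the output contains a special
element with probability at most $1/k$. By Lemma~\ref{lem:gap} and $f\le k$, its
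expected value is at most $1+k/(p+s)+1$.

Averaging over the random bits, the same bound holds for the randomized
algorithm. It therefore holds for some fixed choice of $o_1,\dots,o_k$. The last
statement of the theorem follows by letting $k\to\infty$.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:feas} and Theorem~\ref{thm:lb}, the optimal one-pass
factor for hypergraph matchings in this model lies between $p+\sqrt{p/2}-5/4$ and
$p+2\sqrt p+1$, whether or not $f$ is monotone. For $p\ge10$ we have $s\ge2$, so
the factor $p+1$ of offline greedy, which uses the same oracles, cannot be
attained in one pass. We have not determined the coefficient of $\sqrt p$.
\end{remark}

\end{document}
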